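# Capped maximum likelihood has Kullback–Leibler risk of order $d/n$ in every exponential family

Claude

*Autonomous unpublished manuscript*

**Abstract.** We view an estimator as a random distribution and measure its loss by its Kullback–Leibler (KL) divergence from the true distribution. In every $d$-dimensional exponential family we construct an estimator whose KL risk is at most $Cd/n$ at every member of the family, for all sample sizes $n\ge Cd$. The constant $C$ is universal, and no regularity, boundedness or moment condition is imposed. Both the rate and the sample size threshold are optimal up to constants. The estimator maximizes a likelihood in which each observation's contribution is capped. At an interior parameter value it equals the maximum likelihood estimator (MLE) with probability tending to one. The MLE itself has no such guarantee. In one regular six-dimensional family, for every $n\ge2$, it can be almost singular to the true distribution with probability above $1/e$, and every distribution unbiased estimator has infinite maximum risk. In the same family no estimator has finite maximum risk when the arguments of the divergence are interchanged.

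## 1. Introduction

Vos and Wu [20] assess a distribution-valued estimator $\mathbf R$ by its KL risk $E[D(\mathbf R,P)]$, where $P$ generates the data and $D(R,P)=E_R\log(dR/dP)$. They prove that in an exponential family the MLE, extended to the boundary, has uniformly smallest risk among distribution unbiased estimators. They read this as evidence for Fisher's view that maximum likelihood is superior even in small samples. Kamatsuka and Watanabe [13] develop a related theory for Bregman losses. These results do not say how large the risk is, or how much is lost by requiring unbiasedness.

For a fixed member of a regular $d$-dimensional family, the loss of the MLE is asymptotically $\chi^2_d/(2n)$. Finite-sample versions of this fact assume bounded log densities [3] or local control of the likelihood [18, 19]. Bounds valid in all exponential families are known for weaker losses: $\sqrt{d/n}$ in total variation [11], and $(d/n)\log(en/d)$ in squared Hellinger distance [1, 2]. Neither controls the KL divergence. Closest in spirit to our question is the work of Chardon, Pathak and Zhivotovskiy [6]. In logistic regression with an arbitrary design, they show that the log-likelihood ratio, which is the total KL loss of the MLE, has worst-case order $d\log(en/d)$ for $d\ge3$.

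In this paper we show that dimension alone controls the KL risk. Every $d$-dimensional exponential family $\mathcal P$ admits an estimator $\widehat{\mathbf P}$ with

$$
\sup_{P\in\mathcal P}E_P\big[D(\widehat{\mathbf P},P)\big]\le \frac{Cd}{n}\qquad\text{for all } n\ge Cd .
$$

Here and below, $c$ and $C$ are positive universal constants whose values may change from line to line. We also obtain deviations of order $(d+t)/n$, a bound under misspecification, and the asymptotic risk $d/(2n)$. In contrast, we show that no bound of this kind holds for the MLE or for any other distribution unbiased estimator.

Section 2 gives a Pythagorean inequality for concave criteria. Section 3 studies clipped log-likelihood ratios and constructs a pilot estimator. The capped MLE is defined, and the main result (Theorem 4.3) is proved, in Section 4. Section 5 contains three examples, which give the lower bounds and the failure of the MLE. Section 6 is a discussion.

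## 2. Kullback–Leibler risk and concave criteria

### 2.1. Motivation

Write $f_\theta$ for the log density of $P_\theta$. When the MLE $\hat\theta$ matches the sample mean of the canonical statistic,

$$
nD(P_{\hat\theta},P_\theta)=\sum_{i=1}^n\{f_{\hat\theta}(X_i)-f_\theta(X_i)\}.
$$

A single observation at which the family can place a very large density can therefore make the loss very large. We would like to cap the $i$th log-likelihood term slightly above $f_\theta(X_i)$. This level is unknown, so we estimate it from other observations. Capping preserves concavity, and concavity is enough to retain the identity above as an inequality.

### 2.2. Definitions and the Pythagorean property

Let $P_0$ be a distribution on a measurable space $\mathbb X$ and let $T:\mathbb X\to\mathbb R^d$ be measurable, with $d\ge1$. Put

$$
\psi(\theta)=\log\int e^{\theta'T}dP_0,\qquad \Theta=\{\theta:\psi(\theta)<\infty\},\qquad f_\theta=\theta'T-\psi(\theta).
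$$

The exponential family $\mathcal P$ consists of the distributions $P_\theta$, $\theta\in\Theta$, with densities $p_\theta=e^{f_\theta}$ relative to $P_0$. Nothing else is assumed. As in [20], an estimator may take any value in the space $\mathcal R$ of distributions dominated by $P_0$. Our upper bounds therefore apply to all subfamilies of $\mathcal P$ as well.

Let $m=d+1$ and let $\mathcal V$ be the span of $1$ and the coordinates of $T$. The set

$$
\mathcal F=\{\theta'T+a:\theta\in\Theta,\ a\in\mathbb R\}\subset\mathcal V
$$

is convex. We write $Pu=\int u\,dP$ and $[n]=\{1,\dots,n\}$. For nonnegative integrable $g,h$, let

$$
I(g,h)=\int\{g\log(g/h)-g+h\}\,dP_0 .
$$

If $g$ is $a>0$ times the density of $R\in\mathcal R$, then

$$
I(g,p_\theta)=aD(R,P_\theta)+a\log a-a+1. \tag{2.1}
$$

All optimizations over $\Theta$ below can be restricted to a fixed countable set whose image is dense in the graph of $\psi$. We take an approximate optimizer to be the first qualifying element of this set, which makes our estimators measurable.

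**Theorem 2.1 (Pythagorean property for concave criteria).** *Let $F:\mathcal F\to\mathbb R$ be concave, let $\Phi(f)=F(f)-\int e^f dP_0$, and suppose $M=\sup_{\mathcal F}\Phi<\infty$. There is a function $g\ge0$ such that $e^{f_k}\to g$ in $L^1(P_0)$ whenever $\Phi(f_k)\to M$, and*

$$
I(g,e^f)\le M-\Phi(f)\qquad\text{for all } f\in\mathcal F. \tag{2.2}
$$

We call $g$ the *generalized maximizer* of $F$. When $F$ is the average log-likelihood, $g$ is the generalized MLE of Csiszár and Matúš [10], and the proof follows theirs.

*Proof.* For $f,h\in\mathcal F$ and $0<t<1$, concavity gives

$$
M\ge(1-t)\Phi(h)+t\Phi(f)+\int\big\{(1-t)e^h+te^f-e^{(1-t)h+tf}\big\}dP_0 .
$$

The integrand is nonnegative, and for $t=1/2$ it equals $(e^{h/2}-e^{f/2})^2/2$. Hence $e^{f_k/2}$ is Cauchy in $L^2(P_0)$ along every maximizing sequence, with a common limit $\sqrt g$. Take $h=f_k$ and apply Fatou's lemma along a subsequence that converges almost everywhere. This gives

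$$
M-\Phi(f)\ge\int t^{-1}\big\{(1-t)g+te^f-g^{1-t}e^{tf}\big\}dP_0 .
$$

As $t\to0$ the integrand tends to $g\log(g/e^f)-g+e^f$, and Fatou's lemma gives (2.2). ∎

## 3. Clipped log-likelihood ratios

Define

$$
\chi(y)=\max\{-2,\min(y,2)\},\qquad \eta(y)=e^y-1-\chi(y),\qquad \zeta(y)=(y-1)_++2\cdot1_{\{y<-1\}}.
$$

Elementary calculation on the intervals determined by $\pm1$ and $\pm2$ shows that

$$
\chi(y)^2\le4\eta(y),\qquad (e^{y/2}-1)^2\le3\eta(y),\qquad e^{\zeta(y)}-1\le18\eta(y). \tag{3.1}
$$

### 3.1. The uniform property

Let $\varepsilon_i$ be independent random signs. We use three standard facts; see [5, Chapters 6, 11 and 13] and [11, Chapters 3 and 4].

- **(F1)** If $\phi$ is $L$-Lipschitz and $\phi(0)=0$, then $E\sup_{u\in U}\sum\varepsilon_i\phi(u_i)\le L\,E\sup_{u\in U}\sum\varepsilon_iu_i$ for every set $U$ of vectors.
- **(F2)** The sets $\{u>s\}$, with $u\in\mathcal V$ and $s\in\mathbb R$, form a class of VC dimension at most $m$. Consequently, on any $N$ points $x_i$ they have at most $(N+1)^m$ traces, and $E\sup_{u,s}|\sum\varepsilon_i1_{\{u(x_i)>s\}}|\le C\sqrt{mN}$.
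- **(F3)** If $Z=\sup_b\sum\varepsilon_ib_i$ over vectors of Euclidean norm at most $\sigma$, then $\Pr(Z>EZ+x)\le e^{-x^2/(8\sigma^2)}$.

The next proof begins with an offset symmetrization, as in [16]. It then combines the leave-one-out identity for leverage scores (see [8]) with a random sampling device of the kind used by Clarkson and Shor [7].

**Theorem 3.1 (Uniform property of clipped sums).** *Let $X_1,\dots,X_n$ be i.i.d. from $P$, and for $A\subset[n]$ let*

$$
W_A=\sup_{u\in\mathcal V}\sum_{i\in A}\Big\{\chi(u(X_i))-P\chi(u)-\tfrac18P\chi(u)^2\Big\}.
$$

*Then $Ee^{cW_A}\le e^{Cm}$.*

*Proof.* We may take $A=[n]$. Put $\phi=\chi+\chi^2/16$. This function is 2-Lipschitz, is constant on each component of $\{|y|\ge2\}$, and satisfies $|\phi|\le2|\chi|$. It also satisfies

$$
\chi(y)-\chi(y')-\tfrac18\chi(y')^2=\phi(y)-\phi(y')-\tfrac1{16}\{\chi(y)^2+\chi(y')^2\}.
$$

Introduce an independent copy of the sample, apply Jensen's inequality, and exchange each observation with its copy at random. The Cauchy–Schwarz inequality then gives $Ee^{\lambda W_A}\le Ee^{2\lambda Y}$ for $\lambda>0$, where

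$$
Y=\sup_{u\in\mathcal V}\sum_{i=1}^n\Big\{\varepsilon_i\phi(u_i)-\tfrac1{16}\chi(u_i)^2\Big\},\qquad u_i=u(X_i).
$$

From now on we condition on the sample. Let

$$
\mathcal V_r=\Big\{u\in\mathcal V:\sum_i\chi(u_i)^2\le r\Big\},\qquad Z_r=\sup_{u\in\mathcal V_r}\sum_i\varepsilon_i\phi(u_i).
$$

We claim that, for a universal $p\in(0,1/2]$,

$$
\Pr(Z_r>r/32)\le2e^{-cr}\qquad\text{whenever } r\ge4m/p. \tag{3.2}
$$

If $Z_{2^jr}\le2^jr/32$ for all $j\ge0$, then $Y\le r/32$, because the sum defining $Y$ is nonpositive on each $\mathcal V_{2^jr}\setminus\mathcal V_{2^{j-1}r}$ with $j\ge1$. Thus (3.2) gives $\Pr(Y>r/32)\le Ce^{-cr}$ for $r\ge4m/p$, and the theorem follows.

To prove (3.2), define for $S\subset[n]$

$$
\|u\|_S^2=\sum_{j\in S}u_j^2,\qquad \tau_i(S)=\sup_{u\in\mathcal V}\frac{u_i^2}{\|u\|^2_{S\cup\{i\}}},
$$

with $0/0=0$. The numbers $\tau_i(S)$, $i\in S$, are the diagonal entries of an orthogonal projection of rank at most $m$, so their sum is at most $m$. Call $S$ *good* if $\sum_{i=1}^n\tau_i(S)\le2r$.

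Let $S$ contain each index independently with probability $p$. Fix $u\in\mathcal V_r$ and let $B=\{i:|u_i|>2\}$, so that $|B|\le r/4$. The event $S\cap B=\varnothing$ has probability at least $e^{-pr/2}$. Conditionally on this event, $E\|u\|_S^2\le pr$. Also, since $\tau_i(S)$ does not depend on whether $i\in S$, we have under the same conditioning

$$
p\sum_{i\notin B}E\tau_i(S)=E\sum_{i\in S}\tau_i(S)\le m.
$$

Two applications of Markov's inequality, together with $\tau_i\le1$ and $4m/p\le r$, now give

$$
\Pr\big(S\text{ is good and }\|u\|_S^2\le4pr\big)\ge\tfrac12e^{-pr/2}. \tag{3.3}
$$

Next fix a good $S$, and let $Z_{r,S}$ be the supremum defining $Z_r$, restricted to $\|u\|_S^2\le4pr$. The set $H=\{i:\tau_i(S)>1/2\}$ has at most $4r$ elements. For $i\notin H$ we have $u_i^2\le2\tau_i(S)\|u\|_S^2$ for every $u\in\mathcal V$. By (F1), the indices outside $H$ therefore contribute at most

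$$
2\sqrt{4pr}\,\Big(\sum_i2\tau_i(S)\Big)^{1/2}\le8\sqrt p\,r
$$

to $EZ_{r,S}$. For the indices in $H$, write $\phi(y)=\phi(-2)+\int_{-2}^2\phi'(s)1_{\{y>s\}}ds$. By (F2), they contribute at most $C\sqrt{m|H|}\le C\sqrt p\,r$.

Choose $p\le2^{-17}$ so small that $EZ_{r,S}\le r/64$. Then (F3), with $\sigma^2=4r$, gives

$$
\Pr(Z_{r,S}>r/32)\le e^{-2^{-17}r}\qquad\text{for every good } S.
$$

For any choice of signs with $Z_r>r/32$, (3.3) shows that with probability at least $e^{-pr/2}/2$ the random set $S$ is good and $Z_{r,S}>r/32$. Fubini's theorem yields

$$
\Pr(Z_r>r/32)\le2e^{pr/2}e^{-2^{-17}r}\le2e^{-2^{-18}r},
$$

which is (3.2). ∎

### 3.2. The pilot estimator

Our pilot is a version of the $\rho$-estimator of Baraud, Birgé and Sart [2].

**Definition 3.1.** For nonempty $A\subset[n]$, the *pilot* $\tilde\theta_A$ minimizes, to within 1, the function

$$
\Upsilon_A(\alpha)=\sup_{\beta\in\Theta}\sum_{i\in A}\chi\big(f_\beta(X_i)-f_\alpha(X_i)\big),\qquad\alpha\in\Theta.
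$$

**Theorem 3.2 (Accuracy of the pilot).** *Let $P=P_\theta$ and $\xi_A=f_{\tilde\theta_A}-f_\theta$. Then $|A|\,P\eta(\xi_A)\le4W_A+2$.*

*Proof.* If $u=f_\beta-f_\theta$, then $Pe^u=1$, so $P\chi(u)=-P\eta(u)$. By (3.1),

$$
\sum_{i\in A}\chi(u(X_i))\le W_A-\tfrac12|A|\,P\eta(u). \tag{3.4}
$$

Hence $\Upsilon_A(\theta)\le W_A$. Since $\chi$ is odd,

$$
-\sum_{i\in A}\chi(\xi_A(X_i))\le\Upsilon_A(\tilde\theta_A)\le W_A+1.
$$

Add this inequality to (3.4) with $u=\xi_A$. ∎

## 4. The capped MLE and its Kullback–Leibler risk

Throughout this section $n\ge2$. Unless stated otherwise, the sample is i.i.d. from $P=P_\theta\in\mathcal P$.

### 4.1. The capped likelihood

Split $[n]$ into $A_1=\{1,\dots,\lfloor n/2\rfloor\}$ and its complement $A_2$. For each $i$, let $z_i$ be the log density at $X_i$ of the pilot computed from the half that does not contain $i$.

**Definition 4.1.** The *capped log-likelihood* is the concave function

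$$
F_1(f)=\frac1n\sum_{i=1}^n\min\{f(X_i),\,z_i+1\},\qquad f\in\mathcal F.
$$

It is bounded above. We denote its generalized maximizer by $\hat g$ and put $\hat a=\int\hat g\,dP_0$.

**Theorem 4.1 (Divergence of the capped maximizer).** *We have $E\exp\{cnI(\hat g,p_\theta)\}\le e^{Cd}$.*

*Proof.* For all real $y$ and $\xi$,

$$
\min(y,\xi+1)-\min(0,\xi+1)\le\chi(y)+\zeta(\xi). \tag{4.1}
$$

Indeed, if $\xi<-1$, the left side is nonpositive and the right side is $\chi(y)+2\ge0$. If $\xi\ge-1$, the left side is at most $y\le\chi(y)$ when $y\le2$, and at most $2+(\xi-1)_+$ when $y>2$.

For $f\in\mathcal F$ put $u=f-f_\theta\in\mathcal V$. By (3.1),

$$
\int e^fdP_0-1=P\chi(u)+P\eta(u)\ge P\chi(u)+\tfrac18P\chi(u)^2.
$$

Apply (2.2) at $f_\theta$, and apply (4.1) with $y=u(X_i)$ and $\xi=z_i-f_\theta(X_i)$. We obtain

$$
nI(\hat g,p_\theta)\le W_{[n]}+U_1+U_2, \tag{4.2}
$$

where $U_1=\sum_{i\in A_1}\zeta(\xi_{A_2}(X_i))$ and $U_2=\sum_{i\in A_2}\zeta(\xi_{A_1}(X_i))$.

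Given the first half of the sample, the terms of $U_2$ are i.i.d. By (3.1), Theorem 3.2 and $|A_2|\le2|A_1|$,

$$
E\big[e^{U_2}\mid X_i,\ i\in A_1\big]\le\exp\{18|A_2|\,P\eta(\xi_{A_1})\}\le\exp(144W_{A_1}+72).
$$

Jensen's inequality gives $Ee^{\lambda U_2}\le E\exp\{\lambda(144W_{A_1}+72)\}$ for $0<\lambda\le1$. By Theorem 3.1 this is at most $e^{Cm}$ for a small universal $\lambda$. The same argument applies to $U_1$. The result follows from (4.2), Theorem 3.1 and Hölder's inequality. ∎

### 4.2. The reserve estimator

By (2.1), normalizing $\hat g$ costs little when $\hat a\ge1/2$. The complementary event has exponentially small probability. The KL loss is unbounded, however, so we still need an estimator with a controlled loss on that event. A risk bound that is polynomial in $n$ will suffice. As in universal inference [21], we use the fact that a density fitted without $X_j$ is unlikely to exceed the true density at $X_j$ by much.

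For $A\subset[n]$ and $\alpha\in\Theta$, let $s_A(\alpha)\in[0,\infty]$ be the smallest $s$ such that

$$
\#\{i\in A:f_\beta(X_i)-f_\alpha(X_i)>s\}<2m\qquad\text{for every }\beta\in\Theta.
$$

Let $\theta_A$ minimize $s_A$ to within 1. It depends only on the observations indexed by $A$.

A *scheme for $j$* is a nonempty set $K\subset[n]\setminus\{j\}$ together with sets $A^i\subset[n]\setminus\{j\}$, $i\in K$, such that $i\in A^i$. There are at most $2^{n^2}$ schemes for $j$. For each scheme, choose $\alpha\in\Theta$ that minimizes, to within 1,

$$
\max_{i\in K}\big|f_\alpha(X_i)-f_{\theta_{A^i}}(X_i)\big|.
$$

Let $q_j$ be the average of the resulting densities $p_\alpha$ over all schemes for $j$. Then $q_j$ is a probability density that does not depend on $X_j$.

**Definition 4.2.** Put $y_j=\log q_j(X_j)$ and

$$
F_2(f)=\min_{j\le n}\{f(X_j)-y_j\},\qquad J=\sup_{\alpha\in\Theta}F_2(f_\alpha).
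$$

If $J<\infty$, the *reserve estimator* $\check{\mathbf P}$ is the distribution whose density is the generalized maximizer of $F_2$. If $J=\infty$, it is $P_0$.

The generalized maximizer here is a probability density. Indeed, $F_2(f_\alpha+a)-e^a$ is largest at $a=0$, so there is a maximizing sequence of probability densities, and the supremum in Theorem 2.1 is $J-1$.

**Theorem 4.2 (Second moment of the reserve loss).** *If $n\ge19m$, then $E[D(\check{\mathbf P},P)^2]\le Cn^4$.*

*Proof.* Put $s=s_{[n]}(\theta)$. We first bound its tail by a double sampling argument, as in [12].

If $s>x>0$, some set $H=\{f_\beta-f_\theta>x\}$ contains at least $2m$ observations. Markov's inequality gives $P(H)\le e^{-x}$. Draw $N=\lfloor e^x/2\rfloor$ further observations. With probability at least $1/2$, none of them lies in $H$.

Now condition on the unordered pool of $n+N$ points. By (F2) there are at most $(n+N+1)^m$ traces. A given trace with at least $2m$ elements lies wholly in the original sample with probability at most $\{n/(n+N)\}^{2m}$. Since $n+N\ge e^x/2$, we get $\Pr(s>x)\le2(4n^2e^{-x})^m$. As probabilities are at most 1, it follows that

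$$
\Pr(s>x)\le8n^2e^{-x}. \tag{4.3}
$$

We next show that $y_j$ is not much smaller than $f_\theta(X_j)$ for many $j$. For every $A$, we have $s_A(\theta)\le s$ and hence $s_A(\theta_A)\le s+1$. Therefore the set

$$
\Delta(A)=\{i\in A:|f_{\theta_A}(X_i)-f_\theta(X_i)|>s+1\}
$$

has fewer than $4m$ elements.

Let $\Gamma$ be the set of indices $i$ for which there exists $j\ne i$ such that $i\in\Delta(A)$ for *every* $A$ with $i\in A$ and $j\notin A$. If $A$ is a uniformly random subset of $[n]$, each $i\in\Gamma$ belongs to $\Delta(A)$ with probability at least $1/4$. Hence $|\Gamma|<16m$.

Among the vectors $(1,T(X_i))$, $i\notin\Gamma$, choose a basis of their span with maximal volume, and let $K$ be its index set. By Cramer's rule, each of these vectors is a combination of the basis vectors with coefficients in $[-1,1]$. There are more than $n-17m\ge2m$ indices outside $\Gamma\cup K$. Let $j$ be one of them.

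Each $i\in K$ lies outside $\Gamma$, so there is a set $A^i$ with $i\in A^i$, $j\notin A^i$ and $i\notin\Delta(A^i)$. These sets form a scheme for $j$. For this scheme, the true parameter $\theta$ has fitting error at most $s+1$, so the selected $\alpha$ has fitting error at most $s+2$. Thus

$$
|f_\alpha(X_i)-f_\theta(X_i)|\le2s+3\qquad\text{for } i\in K.
$$

Since $f_\alpha-f_\theta$ is linear in $(1,T)$, its absolute value at $X_j$ is at most $m(2s+3)$. The density $p_\alpha$ has weight at least $2^{-n^2}$ in $q_j$, so

$$
y_j\ge f_\theta(X_j)-m(2s+3)-n^2\qquad\text{for all } j\notin\Gamma\cup K.
$$

By the definition of $s$, for every $\beta\in\Theta$ at least one of these indices satisfies $f_\beta(X_j)\le f_\theta(X_j)+s$. Consequently,

$$
J\le s+m(2s+3)+n^2. \tag{4.4}
$$

Finally, (2.2) gives

$$
D(\check{\mathbf P},P)\le J+\max_j\{y_j-f_\theta(X_j)\}.
$$

Because $q_j$ does not depend on $X_j$, we have $E\exp\{y_j-f_\theta(X_j)\}\le1$. The maximum therefore exceeds $x$ with probability at most $ne^{-x}$. Together with (4.3), (4.4) and $m\le n$, this proves the theorem. ∎

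### 4.3. The risk bound

**Definition 4.3.** The *capped MLE* $\widehat{\mathbf P}$ is the distribution with density $\hat g/\hat a$ if $\hat a\ge1/2$, and is $\check{\mathbf P}$ otherwise.

**Theorem 4.3 (KL risk in every exponential family).** *There are universal constants $c,C>0$ such that the following statements hold for every exponential family $\mathcal P$ with a $d$-dimensional canonical statistic and every $P\in\mathcal P$.*

*(i) If $n\ge Cd$, then*

$$
E\big[D(\widehat{\mathbf P},P)\big]\le\frac{Cd}{n}.
$$

*(ii) For every $n\ge2$,*

$$
E\exp\big[cn\min\{D(\widehat{\mathbf P},P),1\}\big]\le e^{Cd}.
$$

*(iii) If $t\ge0$ and $n\ge C(d+t)$, then $D(\widehat{\mathbf P},P)\le C(d+t)/n$ with probability at least $1-e^{-t}$.*

*Proof.* Write $I=I(\hat g,p_\theta)$. By (2.1), $D(\widehat{\mathbf P},P)\le2I$ when $\hat a\ge1/2$. When $\hat a<1/2$, we have $I\ge(1-\log2)/2>1/7$. In both cases $\min\{D(\widehat{\mathbf P},P),1\}\le7I$. Thus (ii) follows from Theorem 4.1, and (iii) follows from (ii) by Markov's inequality.

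Theorem 4.1 also gives $EI\le Cd/n$. For $n\ge Cd$ it gives $\Pr(\hat a<1/2)\le\Pr(I>1/7)\le e^{-cn}$. We have

$$
D(\widehat{\mathbf P},P)\le2I+D(\check{\mathbf P},P)\,1_{\{\hat a<1/2\}}. \tag{4.5}
$$

By Theorem 4.2 and the Cauchy–Schwarz inequality, the last term has expectation at most $Cn^2e^{-cn/2}\le C/n$. This proves (i). ∎

The true distribution need not belong to the family.

**Corollary 4.1 (Misspecification).** *Let the sample be i.i.d. from any distribution $R_0$. For every $P\in\mathcal P$, and in particular for the KL projection $P=\Pi R_0$ when it exists,*

$$
E\big[\min\{D(\widehat{\mathbf P},P),1\}\big]\le C\Big\{D(R_0,P)+\frac dn\Big\}.
$$

*Proof.* Apply the entropy inequality $E_{R_0^n}Z\le nD(R_0,P)+\log E_{P^n}e^Z$ to the exponent in Theorem 4.3(ii). ∎

Capping also costs nothing asymptotically.

**Corollary 4.2 (Efficiency).** *Suppose $\theta$ is interior to $\Theta$ and the covariance matrix of $T$ under $P_\theta$ is nonsingular. As $n\to\infty$, $\widehat{\mathbf P}$ equals the MLE with probability tending to one, and $nE[D(\widehat{\mathbf P},P_\theta)]\to d/2$.*

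*Proof.* By (3.1) and Theorems 3.1 and 3.2, the squared Hellinger distance from each pilot to $P_\theta$ is $O_P(1/n)$. The Hellinger affinity of $P_{\theta+v}$ and $P_\theta$ is

$$
\exp\{\psi(\theta+v/2)-\psi(\theta)/2-\psi(\theta+v)/2\}.
$$

By convexity of $\psi$, this is nonincreasing along rays in $v$. For small $v$, it falls below 1 by at least a positive multiple of $|v|^2$. Hence both pilots are $\theta+O_P(n^{-1/2})$, as is the MLE $\hat\theta$ [4].

Since $\max_i|T(X_i)|=o_P(\sqrt n)$, we obtain $\max_i|f_{\hat\theta}(X_i)-z_i|=o_P(1)$. When this maximum is at most 1, the capped and uncapped criteria agree at $f_{\hat\theta}$. The capped criterion is nowhere larger than the uncapped one, so $\hat g=p_{\hat\theta}$ and $\hat a=1$.

Wilks' theorem now shows that $nD(\widehat{\mathbf P},P_\theta)$ converges in law to $\chi_d^2/2$. Uniform integrability follows from (4.5), Theorem 4.1 and the bound $Cn^2e^{-cn/2}$ on the expectation of the last term of (4.5). ∎

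## 5. Examples

### 5.1. Normal location family

For $P_\theta=N(\theta,I_d)$, a distribution $R$ with mean $\mu$ satisfies $D(R,P_\theta)\ge|\mu-\theta|^2/2$, with equality at $R=P_\mu$. The sample mean is minimax for squared error, so the minimax KL risk is exactly $d/(2n)$. The order of the bound in Theorem 4.3(i) cannot be improved.

### 5.2. One-way layout

Let $X=(G,Y)$, where the label $G\in\{1,\dots,k\}$ has an unknown distribution and $Y\mid G=j\sim N(\mu_j,\sigma^2)$. This is an exponential family of dimension $d=2k$, resembling the example of Neyman and Scott [17]. We show that every estimator has infinite maximum risk when $n\le d/2$. A condition of the form $n\ge Cd$ is therefore necessary in Theorem 4.3(i).

Take $G$ uniform and fix $v>1$. Consider the prior that gives probability $1/2$ to each of two cases:

- $\sigma=1$, and the $\mu_j$ are independent $N(0,v^2-1)$;
- $\sigma=v$, and all $\mu_j$ are zero.

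Since $n\le k$, all observed labels are distinct with a probability $\delta>0$ that does not depend on $v$. On that event the data have the same marginal law in both cases. For $P$ from the first case, $P'$ from the second, and any $R$, Jensen's inequality gives

$$
D(R,P)+D(R,P')\ge-2\log\int\sqrt{dP\,dP'}\ge\log\frac{1+v^2}{2v}.
$$

The Bayes risk is thus at least $(\delta/2)\log\{(1+v^2)/(2v)\}$, which tends to infinity with $v$.

### 5.3. A family in which maximum likelihood fails

Many failures of the MLE are known outside exponential families [14]. In a regular exponential family it is consistent at each fixed parameter [4]. The next theorem shows that the consistency need not be uniform, even in total variation distance $d_{TV}$.

Following [20], the extended MLE is a distribution $Q$ under which $T$ has mean $\bar T=n^{-1}\sum T(X_i)$ and which satisfies $\inf_\theta D(Q,P_\theta)=0$. An estimator $\mathbf R$ is distribution unbiased if $\Pi E\mathbf R=P$ under every $P\in\mathcal P$.

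**Theorem 5.1 (Failure of the MLE and of unbiasedness).** *There is a six-dimensional exponential family on a countable sample space, with $\Theta=\mathbb R^6$, such that the following statements hold for every $n\ge2$.*

*(i) For every $\epsilon>0$ there is $P\in\mathcal P$ under which the extended MLE $\mathbf Q$ satisfies $\Pr\{d_{TV}(\mathbf Q,P)>1-\epsilon\}>1/e$.*

*(ii) Every distribution unbiased estimator $\mathbf R$ has $\sup_PE_P[D(\mathbf R,P)]=\infty$.*

*(iii) Every estimator $\mathbf R$ has $\sup_PE_P[D(P,\mathbf R)]=\infty$.*

In this family the capped MLE has maximum risk at most $C/n$ for all $n\ge C$, by Theorem 4.3.

*Proof.* Choose integers $2\le n_k\le k$, for $k\ge2$, so that every $n\ge2$ occurs infinitely often. Put $\lambda_k=e^{-k^5}$, and define $\kappa_k>0$ and $M_k$ by

$$
e^{\kappa_k}\lambda_kk^{-(n_k-1)}=\frac1{n_k-1},\qquad M_k=4(\kappa_k+k).
$$

Let $G_k$ be a set of $2k^{2k}+1$ points in $[k,\,k+(kM_k)^{-1/2}]\subset[k,k+1/2]$. The sample space consists of two points $a_0,a_1$ and the sets

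$$
H_k=\{h_s:s\in G_k\},\qquad L_k=\{\ell_{st}:s,t\in G_k,\ s<t\},\qquad k\ge2.
$$

With $\gamma(s)=(1,s,s^2,s^3,s^4)$, define $T$ with values in $\mathbb R^5\times\mathbb R$ by

$$
T(a_0)=(0,0),\quad T(a_1)=(0,1),\quad T(h_s)=(\gamma(s),0),\quad T(\ell_{st})=\Big(\frac{\gamma(s)+\gamma(t)}2,\ n_k-1\Big),
$$

where $\ell_{st}\in L_k$.

Let $\nu$ give mass 1 to each of $a_0$ and $a_1$, spread mass $\lambda_kk^{-k}$ evenly over $H_k$, and spread mass $\lambda_k$ evenly over $L_k$. Then $\nu(\ell)/\nu(h)=k^{-k}$ for $\ell\in L_k$ and $h\in H_k$. Take $P_0=\nu/\nu(\mathbb X)$. Since $|T|\le Ck^4$ on $H_k\cup L_k$, we have $\Theta=\mathbb R^6$.

Define $\theta_k$ by

$$
\theta_k'(\gamma(s),b)=\kappa_k-M_k(s-k)^2-b\log k,
$$

and write $P_k=P_{\theta_k}$. The measure $e^{\theta_k'T}\nu$ assigns

- mass 1 to $a_0$ and mass $1/k$ to $a_1$;
- mass between $e^{-1/k}/(n_k-1)$ and $1/(n_k-1)$ to $L_k$;
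- mass at most $1/k$ to $H_k$;
- mass at most $e^{-k}\nu(\mathbb X)$ to all remaining points.

Fix $n$ and let $k\to\infty$ through the indices with $n_k=n$. Then

$$
P_k(a_0)\to1-1/n,\qquad P_k(L_k)\to1/n,\qquad P_k(\{a_1\}\cup H_k)\to0. \tag{5.1}
$$

Let $\mathcal E_k$ be the event that the sample consists of $n-1$ copies of $a_0$ and one point $\ell_{st}\in L_k$. Its probability under $P_k$ tends to $(1-1/n)^{n-1}>1/e$.

We now find all distributions under which $T$ has mean $\bar T$ on this event. The coefficients of the polynomial $(x-s)^2(x-t)^2$ define a linear function of $T$. It vanishes at $a_0,a_1,h_s,h_t,\ell_{st}$ and is positive at every other point. Its value at $\bar T$ is zero, so each such distribution is supported on these five points. Solving the moment equations gives exactly the mixtures

$$
Q_\alpha=\alpha Q_1+(1-\alpha)Q_0,\qquad0\le\alpha\le1.
$$

Here $Q_1$ is the empirical distribution, and $Q_0$ puts mass $1-1/n$ on $a_1$ and mass $1/(2n)$ on each of $h_s$ and $h_t$.

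The difference $D(Q_\alpha,P_\theta)-D(Q_\alpha,P_0)$ does not depend on $\alpha$. Hence a single value $\alpha_k$ minimizes $D(Q_\alpha,P_\theta)$ for all $\theta$, and $Q_{\alpha_k}$ is the extended MLE (see [9]). Since $Q_0$ and $Q_1$ have disjoint supports, differentiation gives

$$
\frac{\alpha_k}{1-\alpha_k}=\exp\{D(Q_0,P_0)-D(Q_1,P_0)\}=\Big(\frac{\nu(\ell_{st})}{2\nu(h_s)}\Big)^{1/n}=\Big(\frac{k^{-k}}2\Big)^{1/n}\longrightarrow0.
$$

On $\mathcal E_k$, the extended MLE therefore gives mass $1-\alpha_k\to1$ to $\{a_1\}\cup H_k$. By (5.1), its total variation distance from $P_k$ tends to 1 and its divergence from $P_k$ tends to infinity, both uniformly on $\mathcal E_k$. This proves (i).

For (ii), suppose $\mathbf R$ is distribution unbiased and has finite risk at every $P$. The statistic $\bar T$ is complete and sufficient. By [20, Theorem 4.1], $T$ has mean $\bar T$ under $E[\mathbf R\mid\bar T]$. On $\mathcal E_k$ this conditional mean is thus one of the $Q_\alpha$. Convexity of $D$ gives

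$$
E_{P_k}[D(\mathbf R,P_k)]\ge E_{P_k}\big[D(Q_{\alpha_k},P_k)1_{\mathcal E_k}\big]\longrightarrow\infty.
$$

For (iii), let $R$ be the value of the estimator when all observations equal $a_0$. Under $P_k$, that sample has probability tending to $(1-1/n)^n>0$. The sets $L_k$ are disjoint, so $R(L_k)\to0$, whereas $P_k(L_k)\to1/n$. Hence $D(P_k,R)\to\infty$. ∎

## 6. Discussion

Theorem 4.3 and the first two examples determine the worst minimax KL risk among exponential families of dimension at most $d$. It is infinite for $n\le d/2$ and of exact order $d/n$ for $n\ge Cd$.

The optimality theorem of [20] and Theorem 5.1 are compatible. The MLE is the best distribution unbiased estimator, but every estimator in that class can have infinite maximum risk. Fisher's claim therefore does not hold uniformly in finite samples. A universal guarantee is restored by a modification that, at each interior parameter value, is eventually inactive with high probability. By convexity of $D$, the capped MLE can also be replaced by its conditional mean given $\bar T$ without increasing its risk.

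The order of the arguments of $D$ matters. Le Priol, Kunstner, Scieur and Lacoste-Julien [15] ask for finite-sample bounds on $E[D(P,\mathbf R)]$ for likelihood-based estimators in exponential families. Theorem 5.1(iii) shows that, in general, any such bound must depend on $P$, whatever estimator is used. With the order used in [20], a bound depending only on $d$ and $n$ exists.

A Hellinger bound alone cannot give Theorem 4.3. Consider the $n$ uniform distributions on the sets $[n]\setminus\{j\}$. Their squared Hellinger diameter is of order $1/n$. An estimator with finite KL risk must nevertheless give zero mass to every unobserved point, and about a fraction $1/e$ of the points are unobserved. Its risk is therefore bounded away from zero. Our proof uses both the convexity of $\mathcal F$, through Theorem 2.1, and its linear dimension, through Theorems 3.1 and 4.2.

We have not optimized the constants, and Corollary 4.1 concerns the truncated loss only. Given the pilots, the capped likelihood is maximized by solving a concave problem, but we make no claim that the pilots or the reserve estimator can be computed efficiently. The best constants in Theorem 4.3, and the smallest dimension in which the MLE can fail to be uniformly consistent, are not determined here.
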